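\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
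\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}

\title[Vorticity blowup for 3D compressible Euler]{Finite-time vorticity blowup without shock or implosion for 3D compressible Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every barotropic pressure law and every small $\eps>0$, we construct a smooth compactly supported perturbation of the rest state on $\R^3$, of size $O(\eps)$ in every Sobolev norm, whose compressible Euler solution breaks down at a time comparable to $1/\eps$. The vorticity becomes unbounded. The density stays away from vacuum and bounded in $C^{1,\alpha}$ for all $\alpha<1$, and the divergence of the velocity stays bounded. The singularity is therefore neither a shock nor an implosion. It also shows that the classical lower bound $c/\eps$ for the lifespan of small Sobolev data is sharp. The proof uses iterated amplification of localized waves under a one-sided bound for the pressure Hessian, as in recent constructions for incompressible equations. The main new step is an inverse for the linearized compressible system whose bounds are polynomial in the background and uniform in the Mach number.
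\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the barotropic compressible Euler equations on $\R^3$,
\begin{equation}\label{eq:euler}
\rho_t+\diver(\rho u)=0,\qquad u_t+u\cdot\nabla u+\rho^{-1}\nabla p(\rho)=0,
\end{equation}
near the rest state $(\rho,u)=(1,0)$. The pressure $p$ is any function that is smooth near $1$ and has $p'(1)>0$. This covers the polytropic, isothermal and Chaplygin laws. Solutions of \eqref{eq:euler} also solve the full Euler system with constant entropy.

The system is symmetric hyperbolic. Hence data of size $\eps$ in $H^m$, $m>5/2$, have a solution for a time $c/\eps$ \cite{Kato75,Majda}. The known ways in which smoothness then ends, shocks and implosions, are both driven by compression. This leaves two questions. Can vortex stretching alone produce a singularity in a gas? Is the time $c/\eps$ optimal in spite of the dispersion of sound? We answer both affirmatively.

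\begin{theorem}\label{thm:blowup}
There is $\eps_0>0$ such that for every $0<\eps\leq\eps_0$ there is a datum with $(\rho_{\rm in}-1,u_{\rm in})\in C_c^\infty(\R^3)$ and
\[
\norm{(\rho_{\rm in}-1,u_{\rm in})}_{H^m}\leq C_m\eps\qquad\text{for all }m\geq0,
\]
whose smooth solution of \eqref{eq:euler} has maximal lifespan $T_*\in[c/\eps,C/\eps]$ and satisfies
\[
\limsup_{t\to T_*}\norm{\curl u(t)}_{L^\infty}=\infty.
\]
For all $t<T_*$ and $2\leq r<\infty$,
\begin{equation}\label{eq:mainbounds}
\norm{u(t)}_{W^{1,r}}+\norm{\diver u(t)}_{L^\infty}\leq C_r\eps,\qquad
\norm{\rho(t)-1}_{W^{1,\infty}}+\norm{\nabla^2\rho(t)}_{L^r}\leq C_r\eps^2.
\end{equation}
The constants depend only on $p$ and on their subscripts.
\end{theorem}

By Morrey's inequality, $u$ stays bounded in $C^\alpha$ and $\rho$ in $C^{1,\alpha}$ for every $\alpha<1$. Combining the theorem, applied with $\eps/C_m$, with the classical lower bound gives the following.

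\begin{corollary}\label{cor:lifespan}
Let $m>5/2$, and let $\mathcal T_m(\eps)$ be the infimum of the lifespans of all solutions of \eqref{eq:euler} with $\norm{(\rho_{\rm in}-1,u_{\rm in})}_{H^m(\R^3)}\leq\eps$. Then $c_m/\eps\leq\mathcal T_m(\eps)\leq C_m/\eps$ for all small $\eps$.
\end{corollary}

Our profiles $u_{\rm in}/\eps$ depend on $\eps$, and we do not bound their supports uniformly. We make no claim about weighted norms, about multiples of one fixed profile, or about stability of the singularity.

\subsection{Relevant prior work}
Sideris \cite{Sideris} proved breakdown for a class of small data in three dimensions. Shock formation was described by Christodoulou and Miao \cite{CM} for irrotational flow. It was described in the presence of vorticity by Luk and Speck \cite{LS} and by Buckmaster, Shkoller and Vicol \cite{BSV}. At these shocks the density gradient blows up and the vorticity stays bounded. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed implosions, in which the density itself blows up.

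The closest results to Theorem~\ref{thm:blowup} are the vorticity blowup theorems of Chen, Cialdea, Shkoller and Vicol \cite{CCSV} in the plane and of Chen \cite{Chen} in dimensions at least three. There the vorticity blows up at an implosion. In the plane this is forced, because $\curl u/\rho$ is transported. We know of no earlier example of vorticity blowup from smooth data with Lipschitz density.

For small localized data, Hou and Yin \cite{HY} bounded the lifespan from below by the smaller of an exponential time and the reciprocal of the size of the vorticity. The upper bound in \cite{Sideris} is exponential. For the Chaplygin gas, small irrotational data with suitable decay are global, and Gao and Yin \cite{GY} record the case of general small $H^m$ data as open. Theorem~\ref{thm:blowup} shows that such data need not be global.

Our method comes from incompressible fluids. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} obtained forced blowup for the porous media equation by amplifying a sequence of localized oscillations. Our starting point is the paper of Dai \cite{Dai}, which removes the force. There the errors are corrected through a terminal problem for a displacement, and an upper bound for the pressure Hessian prevents exponential losses. This use of the Hessian originates in OpenAI's construction for the incompressible Euler equations \cite{OpenAI}; see also Zheng's exposition \cite{Zheng} and the construction of Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. Subsection~\ref{sec:comparison} lists what we take from each.

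Theorem~\ref{thm:blowup} does not follow from these results through the incompressible limit \cite{KM}. That limit holds only before the singular time, so it gives large vorticity but no singularity at a fixed Mach number.

Section~\ref{sec:local} sets up the Lagrangian formulation and Section~\ref{sec:heuristics} outlines the argument. Section~\ref{sec:amplification} treats the amplitude equations. Section~\ref{sec:iterative} proves the perturbation theorem, and Section~\ref{sec:induction} iterates it.

\textbf{Notation.}
We write $(a\otimes b)_{ij}=a_ib_j$, $(\nabla u)_{ij}=\partial_ju_i$ and $H^\infty=\bigcap_mH^m(\R^3)$. For a function on a time interval times $\R^3$, we set
\[
\norm\varphi_{(r)}=\sup_t\norm{\varphi(t)}_{L^r\cap L^\infty}.
\]

\section{Local theory and elementary identities}\label{sec:local}
After rescaling time and velocity, we assume $p'(1)=1$. We use the following standard facts \cite{Kato75}, \cite[Chapter~2]{Majda}.

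\begin{lemma}\label{lem:local}
Let $m>5/2$. If $\eps$ is small and $\norm{(\rho_{\rm in}-1,u_{\rm in})}_{H^m}\leq\eps$, then \eqref{eq:euler} has a solution on $[0,c_m/\eps]$ with $H^m$ norm at most $C_m\eps$. It is smooth if the datum is in $H^\infty$. Two $C^1$ solutions with values near $(1,0)$ whose data agree on $|x-x_0|\leq r$ agree on $|x-x_0|\leq r-2t$.
\end{lemma}

We seek solutions of \eqref{eq:euler} of the form $(\rho(\eps t,x),\eps u(\eps t,x))$. The rescaled fields solve
\begin{equation}\label{eq:scaled}
\rho_t+\diver(\rho u)=0,\qquad u_t+u\cdot\nabla u+\nabla\pi=0,\qquad
\pi=\eps^{-2}\int_1^\rho\frac{p'(r)}r\,dr.
\end{equation}
Define a smooth function $\sV$ near $0$ by $1/\rho=\sV(\eps^2\pi)$. Then
\begin{equation}\label{eq:state}
\frac{\sV'}{\sV}(\eps^2\pi)=-\frac1{p'(\rho)},\qquad
\nabla\log\rho=\frac{\eps^2\nabla\pi}{p'(\rho)}.
\end{equation}
Fix $0<c_p\leq1/10$ such that $|1/\rho-1|\leq2c_p$ implies $|\rho p'(\rho)-1|\leq1/10$.

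A \emph{motion} on a compact interval $J$ is a map $X(t,y)$ such that $X-\id\in C^\infty(J;H^\infty)$ and $F=\nabla_yX$ satisfies $|\det F-1|\leq c_p$. Each $X(t,\cdot)$ is a proper local diffeomorphism of $\R^3$, hence a diffeomorphism. We regard every field as a function of either the label $y$ or the position $x=X(t,y)$. A dot or $D$ denotes the time derivative at fixed $y$, and $\nabla=F^{-T}\nabla_y$ is the gradient in $x$.

Set $\rho=1/\det F$ and $u=\dot X$, and define the enthalpy $\pi$ by \eqref{eq:scaled}. Then $dy=\rho\,dx$ and the continuity equation holds. Thus $X$ gives a solution of \eqref{eq:scaled} exactly when its \emph{residual}
\[
R=\ddot X+\nabla\pi
\]
vanishes. For any motion we put
\begin{equation}\label{eq:MH}
M=\dot FF^{-1}=\nabla u,\qquad H=-\ddot FF^{-1}=\nabla^2\pi-\nabla R,\qquad \cL=D^2+H,
\end{equation}
and $\diver_\rho\eta=\rho^{-1}\diver(\rho\eta)$. Direct differentiation and the Piola identity give
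\begin{equation}\label{eq:identities}
\dot M+M^2+H=0,\qquad \cL(Fz)=F\ddot z+2\dot F\dot z,\qquad \diver_\rho(Fz)=\diver_yz.
\end{equation}
In $L^2(dy)$, the fields $Fz$ with $\diver_yz=0$ form the orthogonal complement of the fields that are curl-free in $x$.

Short vorticity waves obey the system \cite{CC,FV,LH}
\begin{equation}\label{eq:wave}
\dot\xi=-M^T\xi,\qquad \dot v=-Mv+2\frac{\xi\cdot Mv}{|\xi|^2}\,\xi,\qquad \xi\cdot v=0.
\end{equation}

\begin{lemma}\label{lem:rankone}
Fix a label and a vector $k\ne0$. Let $z(t)\perp k$, $\xi=F^{-T}k$ and $v=F\dot z$. Then \eqref{eq:wave} holds if and only if $\cL(Fz)$ is parallel to $\xi$. In that case, for any constant $g$, the matrix $F^\flat=F(I+g\,z\otimes k)$ has $\det F^\flat=\det F$ and
\[
\dot F^\flat(F^\flat)^{-1}=M+g\,v\otimes\xi,\qquad
-\ddot F^\flat(F^\flat)^{-1}=H-2g\frac{\xi\cdot Mv}{|\xi|^2}\,\xi\otimes\xi.
\]
\end{lemma}
\begin{proof}
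We have $\cL(Fz)=\dot v+Mv$. Differentiating $\xi\cdot v=0$ gives $\xi\cdot\dot v=\xi\cdot Mv$, which proves the equivalence. The rest follows from $k\cdot z=0$, $(F^\flat)^{-T}k=\xi$, $\dot F^\flat=MF^\flat+g\,v\otimes k$ and $\ddot F^\flat=-HF^\flat+g\,\cL(Fz)\otimes k$.
\end{proof}

\section{Heuristics of the construction}\label{sec:heuristics}
This section is a guide and is not used in the proofs.

\subsection{The principal oscillation}
Given a motion with small residual, we add the displacement $\lambda^{-1}\chi(y)f(\lambda k\cdot y)Fz$, where $\chi$ is a cutoff and $f$ is periodic. To leading order this replaces $F$ by the matrix $F^\flat$ of Lemma~\ref{lem:rankone}, with $g=\chi f'$. The velocity gradient gains a large shear, while the density does not change. If $\xi\cdot Mv\geq0$ and the negative part of $f'$ is tiny, the upper bound for $H$ is almost unchanged.

\subsection{Corrections and sound waves}
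The errors that do not oscillate must be removed by solving the linearized system. Its Cauchy problem grows exponentially, since that growth is what amplifies the wave. For an incompressible fluid one prescribes the displacement at both ends of the time interval, and the upper bound for $H$ makes this problem coercive. For a gas the same problem is a Dirichlet problem in time for a wave equation, which is ill posed.

We therefore split the displacement in two. The part that preserves the density solves a two-point problem. The curl-free part solves a Cauchy problem. This raises two difficulties.

First, the usual acoustic energy estimate loses $\exp\int\norm{\nabla u}_\infty dt$. We avoid this by working in the frame of the central particle. There $\nabla u$ is large only where the relative velocity is tiny, so the acoustic coefficients are uniformly Lipschitz \emph{in time}. We commute only with time derivatives and recover space derivatives from ellipticity.

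Second, the two parts are coupled through the unbounded matrix $M$. The acoustic problem gains a derivative and $M$ is uniformly bounded in $L^{12}$. This makes the coupling a contraction on a short time interval.

\subsection{Iteration mechanism}
The $j$th wave reaches gradient size $h_j$ at time $t_j$. Within a further time $h_j^{-1/4}$ it amplifies the next wave by a factor of at least $\exp(h_j^c)$. This exceeds every power of the next frequency that we need. The next wave can thus be switched on after $t_j$ at negligible cost, and the resulting residual is removed at the following stage. Before $t_j$, later stages contribute only slowly varying corrections, which are summable in $C^\infty$.

\subsection{Comparison with the incompressible constructions}\label{sec:comparison}
The successive amplification goes back to \cite{CMZ}. The one-sided profile and the control of non-oscillatory corrections by an upper Hessian bound are taken from \cite{OpenAI,Dai}. The three-dimensional amplification mechanism of Section~\ref{sec:amplification}, including its reduced equation, is that of \cite{OpenAI,ABC}. We prove the form we need but claim no novelty for it. The use of approximate solutions with a cutoff in time, a two-point problem, a frequency truncation and slowly increasing expansion orders appears in \cite{ABC}.

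The new ingredients are the compressible inverse of Proposition~\ref{prop:inverse} and an expansion of the particle map that is uniform in the Mach number $\eps$.

\section{Principal amplification and persistence}\label{sec:amplification}
Let $\delta>0$ be a small absolute constant, fixed in the proof of Proposition~\ref{prop:amplify}. In this section $h$ is sufficiently large, the constants $C$ are absolute and independent of $\delta$, and
\[
h_+=h^{100},\qquad \Sigma=h^\delta=h_+^{\delta/100}.
\]
For a matrix $B$ and nonzero orthogonal vectors $\xi,v$, define the couplings
\[
a(B,\xi,v)=\frac{\xi\cdot Bv}{|\xi||v|},\qquad
\beta(B,\xi,v)=\frac{|\det(\xi,v,Bv)|}{|\xi||v|^2}.
\]

\begin{definition}\label{def:shear}
A \emph{shear configuration} of strength $h$ at time $t_0$ consists of a $C^1$ matrix $B$ on $[t_0,t_0+h^{-1/4}]$ with $|B|^2+|\dot B|\leq h^{1/20}$, and a solution $(\bar\xi,\bar v)$ of \eqref{eq:wave} with $M=B$. At $t_0$ we require $|\bar\xi||\bar v|=h$, and that the couplings $a,\beta$ of $(B,\bar\xi,\bar v)$ satisfy
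\[
\tfrac12\leq a\leq2,\qquad \tfrac12h^{\delta/100}\leq\nu:=(a/\beta)^{1/2}\leq2h^{\delta/100}.
\]
\end{definition}

\subsection{The reduced equation}
\begin{lemma}\label{lem:reduced}
With $\nu$ as above, the equation
\begin{equation}\label{eq:reduced}
\bigl((1+\sigma^4)V_\sigma\bigr)_\sigma=2(\nu^2-\sigma^2)V,\qquad 2\leq\sigma\leq2\Sigma,
\end{equation}
has a positive solution $V_*$ with
\begin{equation}\label{eq:Z}
\Sigma^2V_*(\Sigma)=h_+,\qquad \partial_\sigma\log(\sigma V_*)=\frac{\nu Z(\sigma)}{\sigma^2},\qquad \frac54\leq Z\leq\frac32.
\end{equation}
Every solution satisfies, for $\sigma'\leq\sigma$,
\begin{equation}\label{eq:modelprop}
(|V|+|V_\sigma|)(\sigma)\leq\Sigma^C\frac{V_*(\sigma)}{V_*(\sigma')}(|V|+|V_\sigma|)(\sigma').
\end{equation}
\end{lemma}
\begin{proof}
The substitution in \eqref{eq:Z} turns \eqref{eq:reduced} into
\[
\frac{\sigma^2}\nu Z_\sigma=\frac{2+4Z\nu^{-1}\sigma^{-3}-2\nu^{-2}\sigma^{-2}}{1+\sigma^{-4}}-Z^2.
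\]
We have $32/17\leq2/(1+\sigma^{-4})\leq2$, and $\nu$ is large. Hence the right side is positive at $Z=5/4$ and negative at $Z=3/2$. The solution with $Z(2)=3/2$ gives \eqref{eq:Z}.

For any solution $V$, the Wronskian $(1+\sigma^4)V_*^2(V/V_*)_\sigma$ is constant. Since $\sigma V_*$ increases, $V_*(\sigma)\geq V_*(\sigma')/\Sigma$. Thus $|(V/V_*)_\sigma|$ grows by at most a factor $\Sigma^2$. Integrating and using $|\partial_\sigma V_*|\leq\nu V_*$ gives \eqref{eq:modelprop}.
\end{proof}

\subsection{Stability and transfer to the next stage}
\begin{proposition}\label{prop:amplify}
Given a shear configuration, there are times
\[
t_0<s<s'<t_+<S_+=t_++h_+^{-1/4}\leq t_0+h^{-1/4},\qquad s'-s\geq h^{-1/2},
\]
a positive increasing function $\omega\leq h_+$ on $[s,S_+]$ with $\omega(s')\leq h_+e^{-\nu/3}$, and orthogonal vectors $\xi_*,v_*$ with $1\leq|\xi_*|\leq5$ and $|v_*|\leq\omega(s)$, with the following properties. Let $M$ be continuous on $[s,S_+]$, let $(\xi,v)$ solve \eqref{eq:wave}, and assume
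\[
|M-B-\bar v\otimes\bar\xi|\leq h^{-1},\qquad |\xi(s)-\xi_*|\leq h^{-1}.
\]
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For $s\leq t'\leq t\leq S_+$, we have $|v(t)|\leq h\,\omega(t)|v(t')|/\omega(t')$.
\item If also $|v(s)-v_*|\leq h^{-1}|v_*|$, then on $[s,S_+]$
\[
|\xi||v|\leq5h_+,\qquad 0\leq\xi\cdot Mv\leq3|\xi||v|.
\]
At $t_+$ we have $h_+/2\leq|\xi||v|\leq2h_+$, and the couplings $a_+,\beta_+$ of $(M,\xi,v)$ satisfy
\[
a_+=a\bigl(1+O(\Sigma^{-1})\bigr),\qquad \Sigma/2\leq(a_+/\beta_+)^{1/2}\leq2\Sigma.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\gamma=\sqrt{ah}$, $\iota=\gamma/h=a/\gamma$, $\tau=\gamma(t-t_0)$ and $\sigma=\tau/\nu$. Primes on functions denote $d/d\tau$. Let $s,s',t_+$ correspond to $\sigma=2,3,\Sigma$, and let $\omega=\sigma V_*$. Then $\sigma(S_+)\leq2\Sigma$, and $2\nu\Sigma/\gamma\leq h^{-1/4}$ for small $\delta$. By \eqref{eq:Z},
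\[
\omega(s')\leq e^{-\nu/3}\omega(t_+),\qquad \omega\leq2\omega(t_+)=2h_+/\Sigma.
\]
Below, $\mathfrak e$ denotes any quantity bounded by $\Sigma^Ch^{-1/5}$. We fix $\delta$ so small that each of them is at most $\Sigma^{-10}$.

\medskip\noindent\emph{The frame.}
Complete $e_1=\bar\xi/|\bar\xi|$ and $e_2=\bar v/|\bar v|$ to an orthonormal frame, and write $B_{ij}=e_i\cdot Be_j$. Choose the sign of $e_3$ so that $B_{32}(t_0)=\beta$. By \eqref{eq:wave},
\[
|\dot e_i|\leq C|B|,\qquad \dot e_2=B_{12}e_1-B_{32}e_3.
\]
On the whole interval, $B_{12}$, $B_{32}$ and $|\bar\xi||\bar v|/h$ therefore differ from $a$, $a\nu^{-2}$ and $1$ by $O(h^{-1/5})$.

\medskip\noindent\emph{The wave vector.}
Write $\xi=\xi_1e_1+\iota\kappa e_2+\xi_3e_3$. In the derivative of $\xi\cdot e_2$ the terms containing $B_{12}$ cancel, leaving $-2B_{32}\xi_3-B_{22}\iota\kappa+O(h^{-1}|\xi|)$. So $(\xi_1,\kappa,\xi_3)$ solves a linear system whose matrix is within $O(h^{-1/5})$ of that of
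\[
\xi_1'=-\kappa,\qquad \kappa'=-2\nu^{-2}\xi_3,\qquad \xi_3'=0.
\]
This nilpotent system has propagator bounded by $\Sigma^C$. With $\xi_*=4e_1-4\iota\nu^{-1}e_2+e_3$, Duhamel's formula gives
\[
(\xi_1,\kappa,\xi_3)=(\sigma^2,-2\sigma/\nu,1)+\mathfrak e.
\]

\medskip\noindent\emph{The amplitude.}
Write $v=\iota Ue_1+Ve_2+\iota We_3$. Orthogonality gives $W=-(\xi_1U+\kappa V)/\xi_3$. Up to errors $\mathfrak e(|U|+|V|)$, we have
\begin{equation}\label{eq:Mv}
\begin{gathered}
(e_1\cdot Mv,\ \iota\,e_2\cdot Mv,\ e_3\cdot Mv)=a(V,\,U,\,\nu^{-2}V),\qquad v\cdot\dot e_1=-aV,\\
\xi\cdot Mv=a\bigl[(\sigma^2+\nu^{-2})V-2\sigma\nu^{-1}U\bigr].
\end{gathered}
\end{equation}
With the same errors, \eqref{eq:wave} becomes
\[
V'=-U,\qquad U'=-2V+\frac{2\sigma^2}{1+\sigma^4}\bigl[(\sigma^2+\nu^{-2})V-2\sigma\nu^{-1}U\bigr].
\]
Without the errors this is \eqref{eq:reduced}. Divide by $V_*$ and apply Duhamel's formula and Gronwall's inequality, using \eqref{eq:modelprop}. The true propagator for $(U,V)$ is then bounded by $\Sigma^CV_*(\sigma)/V_*(\sigma')$. Returning to $v$ costs a factor $C/\iota$, which proves (a).

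Put $\zeta=V_*'/V_*=Z\sigma^{-2}-(\nu\sigma)^{-1}$. Let $v_*\perp\xi_*$ have $(U,V)=V_*(-\zeta,1)$ at $\sigma=2$. Under the hypothesis of (b), the same argument gives
\[
(U,V,W)=V_*\bigl[(-\zeta,\ 1,\ \sigma^2\zeta+2\sigma/\nu)+\mathfrak e\bigr].
\]
Hence
\[
|\xi||v|=\sqrt{1+\sigma^4}\,V_*(1+\mathfrak e),\qquad
\xi\cdot Mv=aV_*\bigl(\sigma^2+O(\nu^{-1})\bigr).
\]
This proves all of (b) except the claim about $\beta_+$.

Write $\xi,v,Mv$ as rows in the frame. Multiply the second column by $\iota$ and divide the second row by $\iota$. By \eqref{eq:Mv}, up to an error $\mathfrak eV_*^2$ the determinant equals
\[
a\det\begin{pmatrix}\sigma^2&0&1\\U&V&W\\V&U&\nu^{-2}V\end{pmatrix}
=aV_*^2\bigl[(\sigma^2\zeta+\sigma/\nu)^2+\zeta^2-1\bigr]=aV_*^2(Z^2+\zeta^2-1).
\]
At $\sigma=\Sigma$ we get $a_+/\beta_+=\Sigma^2(1+o(1))/(Z^2-1)$ as $h\to\infty$. Since $9/16\leq Z^2-1\leq5/4$, the claim follows.
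\end{proof}

\subsection{Choice of the periodic profile}
Let $P\geq2$. Fix $\varphi\in C_c^\infty(-1,1)$ with $0\leq\varphi\leq1=\varphi(0)$, and let $\bar\varphi\leq1/(\pi P)$ be the mean of $\varphi(P\theta)$ over $[-\pi,\pi]$. As in \cite{Dai}, let $f$ be the zero-mean $2\pi$-periodic primitive of $(\varphi(P\theta)-\bar\varphi)/(1-\bar\varphi)$. Then
\begin{equation}\label{eq:profile}
f'(0)=1,\qquad -P^{-1}\leq f'\leq1,\qquad \norm{f^{(n)}}_\infty\leq C_nP^n.
\end{equation}

\section{The main iterative theorem}\label{sec:iterative}

\subsection{The iterative perturbation theorem}
The following quantity will stay bounded throughout the iteration:
\begin{equation}\label{eq:K}
\begin{split}
\cK(X)={}&\norm{\dot X}_{(2)}+\norm{\ddot X}_{(2)}+\sup|\tr M|+\sup_t\norm M_{L^{12}}\\
&+\sup\bigl(|\dot X(t,y)-\dot X(t,0)|\,|M(t,y)|\bigr)+\sup_{t,y,\,|e|=1}(e\cdot He)_+ .
\end{split}
\end{equation}
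Fix $K\geq1$ and constants $1=c_0\leq c_1\leq\cdots$. For $n\geq1$ we require $c_n$ to exceed a constant depending only on $n$ and $p$, which arises in Subsection~\ref{sec:newmotion}. Let $\partial=(D,\nabla_y)$. A motion is \emph{$(P,\mu)$-regular} if, for all $\alpha$,
\[
\norm{\partial^\alpha\varphi}_{(2)}\leq c_{|\alpha|}P\mu^{|\alpha|},\qquad
\varphi\in\{D^i(X-\id),\ D^i(F-I)\ (i\leq2),\ \eps\pi\}.
\]
It has \emph{residual at most $A$ at scale $\mu$} if $\norm{\partial^\alpha R}_{(2)}\leq c_{|\alpha|}A\mu^{|\alpha|}$ for all $\alpha$.

Let $2\leq P\leq\mu\leq\lambda$ and $N\in\mathbb N$. Let $J=[t^-,t^+]$, $\hat J=[t^--1/\mu,t^+]$ and $\mathcal B=\{|y|\leq1/\mu\}$. We make three assumptions.
\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item $X$ is a $(P,\mu)$-regular motion on $\hat J$ with residual at most $\lambda^{-2}$ at scale $\mu$. It satisfies $\cK(X)\leq K$ and $|\det F-1|\leq c_p/2$.
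\item We are given $s\in J$, a vector $k$ with $P^{-1}\leq|k|\leq P$, and a nondecreasing function $0<\omega\leq P$ on $[s,t^+]$, extended by zero for $t<s$. For $y\in\mathcal B$ and $\xi=F^{-T}k$, every solution of \eqref{eq:wave} satisfies
\[
|v(t)|\leq P\,\omega(t)|v(t')|/\omega(t'),\qquad s\leq t'\leq t\leq t^+.
\]
\item Either $s=t^-$, or there is $s'\in J$ with $s'\geq s+1/\mu$ and $\omega(s')\leq\lambda^{-4N}$.
\end{enumerate}
Let $v_0\perp k$ be a constant vector with $|v_0|\leq P\omega(s)$. Let $v$ solve \eqref{eq:wave} with $v(s,y)=F(s,y)v_0$. Let $\chi(y)=\chi_0(\mu y)$, where $\chi_0$ is a fixed cutoff supported in the unit ball with $0\leq\chi_0\leq1=\chi_0(0)$. With $f$ from \eqref{eq:profile}, the principal increments are
\begin{equation}\label{eq:principal}
M_\lambda=g\,v\otimes\xi,\qquad
H_\lambda=-2g\frac{\xi\cdot Mv}{|\xi|^2}\,\xi\otimes\xi,\qquad
g=\mathbf 1_{t\geq s}\,\chi(y)f'(\lambda k\cdot y).
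\end{equation}

\begin{theorem}\label{thm:step}
There are constants $c_K>0$, $Q\in\mathbb N$ and $Q_N$, depending only on $p$, $K$, $(c_n)$ and, for $Q_N$, on $N$, with the following property. Assume \textup{(H1)--(H3)} and
\[
0<\eps\leq c_K,\qquad \mu^{-1}\leq|J|\leq c_K,\qquad N\geq3Q,\qquad \lambda\geq\max(\mu^Q,P^{Q_N}).
\]
Then there is a motion $X^+$ on $J$ such that:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $X^+$ is $(P^Q,\lambda^Q)$-regular and has residual at most $\lambda^{-N}$ at scale $\lambda^Q$.
\item Each of the following has $\norm\cdot_{(2)}$ norm at most $\lambda^{-1/2}$:
\[
D^i(X^+-X)\ (i\leq2),\quad \eps(\pi^+-\pi),\quad \det F^+-\det F,\quad M^+-M-M_\lambda,\quad H^+-H-H_\lambda .
\]
Here the two motions are compared at the same label.
\item If $s>t^-$, then on $[t^-,s]$ we have $\norm{\partial^\alpha(X^+-X)}_{(2)}\leq\lambda^{-1}\mu^{|\alpha|}$ for $|\alpha|\leq N/Q$.
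\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. We write $A\lesssim B$ if $A\leq P^CB$, where this exponent $C$ may depend on $p$, $K$, $(c_n)$, $N$ and the number of derivatives taken. Finitely many such factors can be absorbed by a small power of $\lambda$, by increasing $Q_N$. In contrast, the exponent in $\mu^C$ is always absolute. No constant depends on $\eps$.

We write $\varphi=O_r(A)$ if $\norm{\partial^\alpha\varphi}_{(r)}\lesssim A\mu^{|\alpha|}$ for all $\alpha$. Then
\[
O_\infty(A)O_r(B)\subset O_r(AB),\qquad O_2(A)O_2(B)\subset O_{6/5}(AB).
\]
By (H1), the fields $F^{\pm1}$, $M$, $H$, $\rho$, $\dot X$, $\ddot X$, $\nabla\pi=R-\ddot X$, $\xi$ and $|\xi|^{-2}$ are $O_\infty(1)$. We may also assume $|R|+|\nabla R|\leq1$.

We use Seeley's extension operator \cite{Seeley} in time. It extends functions from an interval of length at least $1/\mu$ to $\R$, commutes with $\nabla_y$, and is bounded for each norm $\sum_{|\alpha|\leq n}\Lambda^{-|\alpha|}\norm{\partial^\alpha\varphi}_{(r)}$, uniformly in $\Lambda\geq\mu$.

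\subsection{An inverse for the linearized equation}
\begin{proposition}\label{prop:inverse}
If $c_K$ is small enough, then for all $\ff=O_2(A)$ and $\fg=O_{6/5}(A)$ on $J$ there are $\eta,q\in C^\infty(J;H^\infty)$ with
\begin{equation}\label{eq:linear}
\cL\eta+\nabla q=\ff,\qquad \diver_\rho\eta+\frac{\eps^2q}{p'(\rho)}=\fg,
\end{equation}
such that $\eta$, $\nabla q$ and $\eps q$ are $O_2(\mu^CA)$.
\end{proposition}

\begin{proof}
The field $F\nabla_y\Delta_y^{-1}\fg$ is $O_2(A)$, and its $\diver_\rho$ is $\fg$. Subtracting it, we may assume $\fg=0$ and $\ff=O_2(\mu^2A)$. Extend $\ff$ to $\hat J$. Let $\av{\cdot,\cdot}$ and $\norm\cdot$ be the inner product and norm of $L^2(\hat J\times\R^3,dt\,dy)$, and put
\[
\norm\varphi_{H^n_\mu}=\sum_{|\alpha|\leq n}\mu^{-|\alpha|}\norm{\partial^\alpha\varphi}.
\]
In this proof, constants written as $C$ or $C_n$ are independent of $P$ and $\mu$. We seek the displacement in the form $\eta+Fz$, where $\eta$ is curl-free in $x$ and $\diver_yz=0$. By \eqref{eq:state}, the second equation in \eqref{eq:linear} then says
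\begin{equation}\label{eq:q}
q=q[\eta]:=-\eps^{-2}p'(\rho)\diver_\rho\eta=-\eps^{-2}p'(\rho)\diver\eta-\eta\cdot\nabla\pi .
\end{equation}

\medskip\noindent\emph{Step 1: the acoustic problem.}
In Steps 1 and 2 we use the coordinates $(t,x-X(t,0))$ and write $\partial=(\partial_t,\nabla)$. Thus
\[
D=\partial_t+w\cdot\nabla,\qquad w=\dot X-\dot X(t,0).
\]
The change of variables and its inverse have first derivatives $O_\infty(1)$. So the norms $H^n_\mu$ in the two coordinate systems agree up to $\lesssim$.

For curl-free $\eta$ we have $\nabla\diver\eta=\Delta\eta$. Using \eqref{eq:q}, we obtain
\[
\mathcal A\eta:=\rho\bigl(\cL\eta+\nabla q[\eta]\bigr)
=\rho\eta_{tt}+2\rho w\cdot\nabla\eta_t-b^{ij}\partial_i\partial_j\eta+b_1\nabla\eta+b_0\eta,
\]
where
\[
b^{ij}=\eps^{-2}\rho p'(\rho)\delta_{ij}-\rho w_iw_j,\qquad b_0=\rho(H-\nabla^2\pi)=-\rho\nabla R.
\]
By \eqref{eq:state}, $b_1$ is linear in $Dw$ and $\nabla\pi$, with coefficients that are smooth functions of $\rho$. Moreover,
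\[
\partial_tw=\ddot X-\ddot X(t,0)-Mw,\qquad
\partial_t\rho=-\rho\tr M-w\cdot\nabla\rho=-\diver(\rho w),\qquad |\nabla\rho|\leq C\eps^2.
\]
Since $|w||M|\leq K$, it follows from \eqref{eq:K} that
\begin{equation}\label{eq:coefficients}
|\partial_t(\rho,\rho w,\eps^2b)|+|\nabla b|+|b_1|+|b_0|\leq C,\qquad |\eps^2b-I|\leq\tfrac12 .
\end{equation}
In addition, $b_0$, $b_1$ and all first derivatives of $\rho$, $\rho w$ and $\eps^2b$ are $O_\infty(1)$.

Let $\Pi=\nabla\Delta^{-1}\diver$. For a smooth source $\mathfrak h$ vanishing near the left endpoint of $\hat J$, consider
\begin{equation}\label{eq:acoustic}
\Pi\mathcal A\eta=\Pi(\rho\mathfrak h),\qquad \Pi\eta=\eta,
\end{equation}
with zero Cauchy data at that endpoint. Define
\[
E(\eta)^2=\int\rho|\eta_t|^2+b^{ij}\partial_i\eta\cdot\partial_j\eta+|\eta|^2\,dx.
\]
This is comparable to $\norm{(\eta_t,\eps^{-1}\nabla\eta,\eta)}_{L^2}^2$. For any curl-free $\eta$, test $\Pi\mathcal A\eta$ with $\eta_t=\Pi\eta_t$ and use \eqref{eq:coefficients}. This gives the first of the estimates
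\begin{equation}\label{eq:energy}
\frac d{dt}E(\eta)\leq CE(\eta)+C\norm{\Pi\mathcal A\eta}_{L^2},\qquad
\eps^{-2}\norm{\nabla^2\eta}_{L^2}\leq2\norm{\Pi(b^{ij}\partial_i\partial_j\eta)}_{L^2}.
\end{equation}
The second follows from $\Pi\Delta\eta=\Delta\eta$ and $|\eps^2b-I|\leq1/2$.

\medskip\noindent\emph{Step 2: higher acoustic estimates.}
For a solution of \eqref{eq:acoustic}, let $E_0=E(\eta)$. For $n\geq1$ let
\[
E_n=E(\partial_t^n\eta)+\eps^{-2}\sum_{|\alpha|=n-1}\norm{\nabla^2\partial^\alpha\eta}_{L^2},\qquad
L_n=\sum_{i<n}\mu^{n-i}E_i+\sum_{|\alpha|\leq n}\mu^{n-|\alpha|}\norm{\partial^\alpha\mathfrak h}_{L^2}.
\]
Then $E_n$ controls all derivatives of $\eta$ of order $n+1$.

Apply $\partial_t^n$ to \eqref{eq:acoustic}. The terms with exactly one derivative on $\rho$, $\rho w$ or $b$ are at most $C_nE_n$ in $L^2$, by \eqref{eq:coefficients}. Those with $i\geq2$ derivatives on these coefficients are $\lesssim\mu^{i-1}E_{n-i+1}\leq L_n$. The source and the commutators with $b_0$ and $b_1$ are $\lesssim L_n$. Hence
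\[
\frac d{dt}E(\partial_t^n\eta)\leq C_nE_n+P^{C_n}L_n.
\]
Next apply $\partial^\alpha$ with $|\alpha|=n-1$, and use the second estimate in \eqref{eq:energy}. Now all commutators are $\lesssim L_n$, so
\[
\eps^{-2}\norm{\nabla^2\partial^\alpha\eta}_{L^2}\leq C\norm{\partial^\alpha\eta_{tt}}_{L^2}+C\norm{\nabla\partial^\alpha\eta_t}_{L^2}+P^{C_n}L_n.
\]
The first two terms on the right contain fewer space derivatives than the left side. Induction on the number of space derivatives in $\alpha$ gives $E_n\leq C_nE(\partial_t^n\eta)+P^{C_n}L_n$.

Gronwall's inequality therefore applies with a rate independent of $P$ and $\mu$. It gives $\norm{E_n}_{L^2_t}\lesssim\norm{L_n}_{L^2_t}$. By induction on $n$, $\norm{E_n}_{L^2_t}\lesssim\mu^n\norm{\mathfrak h}_{H^n_\mu}$. With \eqref{eq:q}, we conclude that
\begin{equation}\label{eq:acoustichigh}
\norm\eta_{H^{n+1}_\mu}+\norm{\eps q[\eta]}_{H^n_\mu}\lesssim\norm{\mathfrak h}_{H^n_\mu}.
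\end{equation}

To construct $\eta$, compose $\Pi$ with the Fourier projection onto a large ball. Then \eqref{eq:acoustic} becomes a linear ODE in a Hilbert space, and all the estimates above hold unchanged. A weak limit is a smooth solution, and it is unique by \eqref{eq:energy}. Write $\eta=G\mathfrak h$. By density, $G$ extends to $L^2$, and \eqref{eq:acoustichigh} holds for $H^n$ sources vanishing near the left endpoint.

\medskip\noindent\emph{Step 3: a weighted bound.}
Let $\sW=1+|M|^4$. Since $\norm M_{L^{12}}\leq K$, the H\"older and Sobolev inequalities give $\norm{\sW\eta}_{L^2}\leq CE(\eta)$. So \eqref{eq:energy} yields $\norm{\sW G}\leq C|J|$ for the operator norm on $L^2(dt\,dy)$.

The operators $D^2$ and $\eta\mapsto\nabla q[\eta]$ are formally symmetric for $\av{\cdot,\cdot}$. Hence $G^*$ solves \eqref{eq:acoustic} backward in time, with $H^T$ in place of $H$. This only transposes $b_0$, so $\norm{G\sW}=\norm{\sW G^*}\leq C|J|$. The three lines theorem, applied to $\sW^\zeta G\sW^{1-\zeta}$ on $0\leq\operatorname{Re}\zeta\leq1$, gives
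\begin{equation}\label{eq:weighted}
\norm{\sW^{1/2}G\sW^{1/2}}\leq C|J|.
\end{equation}

\medskip\noindent\emph{Step 4: the two-point problem.}
Return to label coordinates. Let $\mathcal Z$ be the space of $z\in H^1_0(\hat J;L^2)$ with $\diver_yz=0$, with the norm $\norm{D(Fz)}$. Given $\eta\in L^2$, we seek $z\in\mathcal Z$ such that for all $z'\in\mathcal Z$,
\begin{equation}\label{eq:twopoint}
\av{D(Fz),D(Fz')}-\av{HFz,Fz'}=2\av{\eta,\dot F\dot z'}+\av{(H-H^T)\eta-\ff,Fz'}.
\end{equation}
We have $\norm{Fz}\leq|\hat J|\norm{D(Fz)}$ and $e\cdot He\leq K|e|^2$. So for small $c_K$, the left side with $z'=z$ is at least $\frac12\norm{D(Fz)}^2$. Also $|H-H^T|\leq2$ by \eqref{eq:MH}. The identity $\dot F\dot z=MD(Fz)-M^2Fz$ gives
\begin{equation}\label{eq:coupling}
\norm{\sW^{-1/2}\dot F\dot z}\leq C\norm{D(Fz)}.
\end{equation}
The Lax--Milgram lemma now provides a unique solution, and
\begin{equation}\label{eq:twopointlow}
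\norm{D(Fz)}\leq C\bigl(\norm{\sW^{1/2}\eta}+\norm\ff\bigr).
\end{equation}

We claim that, when $\eta\in H^n$,
\begin{equation}\label{eq:twopointhigh}
\norm z_{H^n_\mu}+\norm{\dot z}_{H^n_\mu}\lesssim\norm\eta_{H^n_\mu}+\norm\ff_{H^n_\mu}.
\end{equation}
The right side of \eqref{eq:twopoint} is $\av{\ff_1,\dot z'}+\av{\ff_0,z'}$, where $\ff_0,\ff_1$ are linear in $(\eta,\ff)$ with coefficients $O_\infty(1)$. The form on the left has coefficients $O_\infty(1)$. It is coercive in $(z,\dot z)$ with constant at least $P^{-C}$, and $\mathcal Z$ is invariant under translations in $y$. Difference quotients and induction thus bound the $y$ derivatives in \eqref{eq:twopointhigh}.

For time derivatives, let $\mathbb P$ be the Leray projection in $y$. The equation reads
\[
\mathbb P(F^TF\ddot z)=\mathbb P(\dot\ff_1-\ff_0-2F^T\dot F\dot z).
\]
The operator $\mathbb PF^TF\mathbb P$ is coercive on solenoidal fields, with constant at least $P^{-C}$. Differentiating, we obtain
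\[
\norm{\ddot z}_{H^{n-1}_\mu}\lesssim\mu\norm{\ff_1}_{H^n_\mu}+\norm{\ff_0}_{H^{n-1}_\mu}+\norm{\dot z}_{H^{n-1}_\mu}.
\]
This completes the induction for \eqref{eq:twopointhigh}.

\medskip\noindent\emph{Step 5: coupling the two problems.}
Let $0\leq\vartheta_0(t)\leq1$ be $O_\infty(1)$, equal to one on $J$ and zero near the left endpoint of $\hat J$. Given $z\in\mathcal Z$, put
\begin{equation}\label{eq:loop}
\eta=G\bigl[\vartheta_0(\ff-2\dot F\dot z)\bigr]
\end{equation}
and solve \eqref{eq:twopoint}. By \eqref{eq:weighted}, \eqref{eq:coupling} and \eqref{eq:twopointlow}, this affine map of $\mathcal Z$ has Lipschitz constant at most $C|J|\leq1/2$. Its fixed point satisfies $\norm{\dot z}\lesssim\norm\ff$. Now apply \eqref{eq:acoustichigh} and \eqref{eq:twopointhigh} alternately. Each round gains one derivative, so for every $n$,
\[
\norm{(\eta,z,\eps q[\eta])}_{H^n_\mu}\lesssim\norm\ff_{H^n_\mu}.
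\]

It remains to show that $\mathfrak r=\cL(\eta+Fz)+\nabla q[\eta]-\ff$ vanishes on $J$. The field $F\ddot z$ is orthogonal to curl-free fields. By \eqref{eq:identities} and \eqref{eq:loop}, so is $\mathfrak r(t)$ for $t\in J$.

For smooth $z'\in\mathcal Z$ with compact support in time, integration by parts and \eqref{eq:identities} give
\[
\av{\cL\eta,Fz'}=\av{\eta,\cL(Fz')}+\av{(H-H^T)\eta,Fz'}
=2\av{\eta,\dot F\dot z'}+\av{(H-H^T)\eta,Fz'}.
\]
Thus \eqref{eq:twopoint} says $\av{\mathfrak r,Fz'}=0$. Hence $\mathfrak r=0$ on $J$. Sobolev embedding at scale $1/\mu$ gives the stated bounds for $\eta+Fz$ and $\eps q$. The equation then gives the bound for $\nabla q$.
\end{proof}

\subsection{The approximate solution}\label{sec:approx}
A \emph{profile} is a smooth function $\varphi(t,y,\theta)$, with $t\in J$, that is $2\pi$-periodic in $\theta$. Let $\av\varphi$ be its mean in $\theta$, let $\widetilde\varphi=\varphi-\av\varphi$, and let $\partial_\theta^{-1}$ be the zero-mean primitive. Derivatives in $t$ and $y$ are taken at fixed $\theta$.

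We write $\varphi\in\cP_r(A)$ if $\av\varphi=O_r(A)$, if $\widetilde\varphi$ vanishes for $y\notin\mathcal B$, and if
\[
|\partial^\alpha\partial_\theta^n\widetilde\varphi|\lesssim A\,\omega(t)\mu^{|\alpha|}\qquad\text{for all }\alpha,n.
\]
In particular $\widetilde\varphi=0$ for $t<s$. Since $\omega\leq P$, these classes obey the same product rules as $O_r$.

\begin{lemma}\label{lem:osc}
If $\mathfrak h\in\cP_2(A)$ has zero mean, there is a zero-mean $z\in\cP_2(A)$ with $z\perp k$ such that $\cL(Fz)+\mathfrak h$ is parallel to $\xi$.
\end{lemma}
\begin{proof}
The condition says that $F^T(F\ddot z+2\dot F\dot z+\mathfrak h)$ is parallel to $k$. This is a linear first-order ODE for $\dot z$ in the fixed plane $k^\perp$, with coefficients $O_\infty(1)$. Solve it with $z=\dot z=0$ at $t=s$. By Lemma~\ref{lem:rankone} and (H2), its propagator is $\lesssim\omega(t)/\omega(t')$ for $y\in\mathcal B$. Duhamel's formula and induction bound the $y$ and $\theta$ derivatives of $\dot z$, and the equation bounds its time derivatives. Since $\omega$ is nondecreasing, the same bounds hold for $z$.
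\end{proof}

\subsubsection{The profile equations}
Let $\eta$ be a vector profile, $q=q(t,y)$ a scalar, and $\varpi$ a scalar profile with zero mean. Evaluating at $\theta=\lambda k\cdot y$, set
\[
X^\sharp=X+\lambda^{-1}\eta,\qquad \pi^\sharp=\pi+\lambda^{-1}\psi,\qquad \psi=q+\lambda^{-1}\varpi-\eta\cdot\ddot X.
\]
For now $\pi^\sharp$ is not required to be the enthalpy of $X^\sharp$. The pair has two defects,
\begin{equation}\label{eq:defects}
R^\sharp=\ddot X^\sharp+(F^\sharp)^{-T}\nabla_y\pi^\sharp,\qquad \cD^\sharp=\det F^\sharp-\sV(\eps^2\pi^\sharp).
\end{equation}

We have $F^\sharp=(I+\Xi)F$, where $\Xi=\eta_\theta\otimes\xi+\lambda^{-1}\nabla\eta$. After evaluation, the gradient of $\lambda^{-1}\eta\cdot\ddot X$ is $\Xi^T\ddot X-\lambda^{-1}H^T\eta$. Therefore $(I+\Xi)^TR^\sharp=\lambda^{-1}\cF$, where
\begin{equation}\label{eq:F}
\begin{split}
\cF&=\cL\eta+\nabla q+(\varpi_\theta+\eta_\theta\cdot\ddot\eta)\,\xi+\lambda^{-1}\mathcal M,\\
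\mathcal M&=\lambda^2R+\lambda(H^T-H)\eta+\nabla\varpi+(\nabla\eta)^T\ddot\eta .
\end{split}
\end{equation}
For the second defect, we use $\adj(I+\eta_\theta\otimes\xi)=(1+\xi\cdot\eta_\theta)I-\eta_\theta\otimes\xi$, Taylor's formula for $\sV$, \eqref{eq:state}, and $\ddot X=R-\nabla\pi$. They give $\rho\cD^\sharp=\xi\cdot\eta_\theta+\lambda^{-1}\cG$, where
\begin{equation}\label{eq:G}
\begin{split}
\cG&=\diver_\rho\eta+\frac{\eps^2q}{p'(\rho)}+(\xi\cdot\eta_\theta)\diver\eta-\xi\cdot(\nabla\eta)\eta_\theta+\lambda^{-1}\mathcal N,\\
\mathcal N&=\frac{\eps^2(\varpi-\lambda R\cdot\eta)}{p'(\rho)}+\tr\bigl[(I+\eta_\theta\otimes\xi)\adj\nabla\eta\bigr]+\frac{\det\nabla\eta}\lambda+(\eps^2\psi)^2\,\Theta\Bigl(\rho,\frac{\eps^2\psi}\lambda\Bigr).
\end{split}
\end{equation}
Here $\Theta$ is a smooth function determined by $p$.

Below, $\eta$, $\nabla q$ and $\eps q$ always lie in $\cP_2(1)$, and $\varpi$ lies in $\cP_2(\mu^2)$. So the last argument of $\Theta$ is small. Recall that $R=O_2(\lambda^{-2})$ and $H^T-H=O_2(\mu\lambda^{-2})$. Every term of $\mathcal N$ is either supported in $\mathcal B$ or has two $L^2$ factors. The product rules give
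\[
\mathcal M\in\cP_2(\mu^C),\qquad \mathcal N\in\cP_{6/5}(\mu^C).
\]
They also show that a change of $(\eta,\nabla q,\eps q,\varpi)$ in $\cP_2(A)$, with $A\leq1$, changes $\mathcal M$ by $\cP_2(\mu^CA)$ and $\mathcal N$ by $\cP_{6/5}(\mu^CA)$.

\subsubsection{The principal wave}
If $s=t^-$, let $\vartheta\equiv1$. Otherwise let $\vartheta(t)=O_\infty(1)$ vanish for $t\leq s$ and equal one for $t\geq s'$. Put
\[
z_0=\int_s^tF^{-1}v\,dt',\qquad \eta_0=\vartheta\chi f(\theta)Fz_0,\qquad \cE=\chi f(\theta)\,[D^2,\vartheta](Fz_0).
\]
The argument of Lemma~\ref{lem:osc}, with $\dot z_0(s)=v_0$, gives $\eta_0\in\cP_2(1)$. By (H3), $\cE$ is $O_2(\mu^2\lambda^{-4N})$ uniformly in $\theta$. We leave this term uncorrected.

We say that $(\eta,q,\varpi)$ has \emph{error $A$} if
\[
\cF-\cE\in\cP_2(A),\qquad \xi\cdot\eta_\theta+\lambda^{-1}\widetilde\cG\in\cP_{6/5}(A),\qquad \av\cG=O_{6/5}(A).
\]
Start with $\eta=\eta_0$ and $q=0$. By Lemma~\ref{lem:rankone}, $\cL\eta_0-\cE$ is parallel to $\xi$. Both $f$ and $ff'$ have zero mean, so a choice of $\varpi\in\cP_2(\mu^2)$ gives $\cF-\cE=\lambda^{-1}\mathcal M$. For the same reason $\av\cG=\lambda^{-1}\av{\mathcal N}$. Also $\xi\cdot\partial_\theta\eta_0=0$. The initial error is therefore $\lambda^{-1}\mu^C$.

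\subsubsection{Successive corrections}
Suppose the error is $A$. We make three corrections, recomputing $\cF$ and $\cG$ after each. Call a term \emph{small} if it lies in the relevant class with size $\lambda^{-1}\mu^CA$.

(i) Add to $\eta$ the zero-mean profile
\[
\eta^{(1)}=-\frac{\xi}{|\xi|^2}\,\partial_\theta^{-1}\bigl(\xi\cdot\eta_\theta+\lambda^{-1}\widetilde\cG\bigr)+Fz.
\]
Here Lemma~\ref{lem:osc} provides $z\perp k$ such that $\cL\eta^{(1)}+\widetilde\cF-\cE$ is parallel to $\xi$. Then $\eta^{(1)}\in\cP_2(\mu^2A)$. By \eqref{eq:F} and \eqref{eq:G}, the new error is at most $\mu^CA$. Moreover, $\xi\cdot\eta_\theta+\lambda^{-1}\widetilde\cG$ is now small, and $\widetilde\cF-\cE$ is parallel to $\xi$ up to a small term.

(ii) Add to $(\eta,q)$ the solution $(\eta^{(2)},q^{(2)})$ of \eqref{eq:linear} with $\ff=-\av\cF$ and $\fg=-\av\cG$. It does not depend on $\theta$. Apart from small terms, the other changes in $\cF$ and $\cG$ are, respectively,
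\[
(\eta_\theta\cdot\ddot\eta^{(2)})\,\xi\qquad\text{and}\qquad(\xi\cdot\eta_\theta)\diver\eta^{(2)}-\xi\cdot(\nabla\eta^{(2)})\eta_\theta.
\]
Both have zero mean, so $\av\cF$ and $\av\cG$ become small. The first is parallel to $\xi$, and the second enters the error with the factor $\lambda^{-1}$. Hence the gains of (i) persist.

(iii) Add $-|\xi|^{-2}\partial_\theta^{-1}\bigl(\xi\cdot(\widetilde\cF-\cE)\bigr)$ to $\varpi$. This removes the component of $\widetilde\cF-\cE$ along $\xi$ and otherwise adds only small terms.

The three corrections lie in $\cP_2(\mu^CA)$, and the new error is $\lambda^{-1}\mu^CA$. The exponent $C$ is the same in every round. Choose $Q$ so large that $\lambda\geq\mu^Q$ implies $\mu^{2C+3}\leq\lambda^{1/8}$. After at most $8N$ rounds the error is $\lambda^{-4N}$, and the sum of all corrections lies in $\cP_2(\lambda^{-7/8})$. This also justifies the standing bounds on the unknowns.

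Let $F^\flat=F+\partial_\theta\eta_0\otimes k$. After evaluation at $\theta=\lambda k\cdot y$, we have
\begin{equation}\label{eq:sharpclose}
\norm{D^i(X^\sharp-X)}_{(2)}+\norm{D^i(F^\sharp-F^\flat)}_{(2)}+\norm{\eps(\pi^\sharp-\pi)}_{(2)}\lesssim\lambda^{-3/4},\qquad i\leq2.
\end{equation}
Since $\det F^\flat=\det F$, it follows that $|(I+\Xi)^{-1}|\lesssim1$. Hence
\begin{equation}\label{eq:sharpdefect}
\norm{R^\sharp}_{(2)}+\norm{\cD^\sharp}_{(6/5)}\lesssim\lambda^{-4N}.
\end{equation}
For $t<s$ there is no oscillation, and $X^\sharp-X=O_2(\lambda^{-15/8})$.

Because $\sV(r)=1-r+O(r^2)$, any pair $(X,\pi)$ satisfies
\begin{equation}\label{eq:linearpart}
\cD=\ell+\text{terms at least quadratic in }(F-I,\eps^2\pi),\qquad \ell:=\diver_y(X-\id)+\eps^2\pi.
\end{equation}
With this identity, the profile bounds give, for all $\alpha$,
\begin{equation}\label{eq:sharphigh}
\norm{\partial^\alpha(X^\sharp-\id,\,F^\sharp-I,\,\nabla_y\pi^\sharp,\,\eps\pi^\sharp)}_{(2)}+\norm{\partial^\alpha\ell^\sharp}_{(6/5)}\lesssim\lambda^{|\alpha|}.
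\end{equation}

\subsection{The new motion}\label{sec:newmotion}
The constants in \eqref{eq:sharphigh} depend on $N$, and $\cD^\sharp$ need not be small compared with $\eps^2$. We remove the first problem by smoothing and the second by Moser's method \cite{Moser}.

\begin{lemma}\label{lem:moser}
Let $\Lambda\geq2$ and $|J|\geq1/\Lambda$. Let $X-\id$ and $\pi$ belong to $C^\infty(J;H^\infty)$, with $|\det F-1|\leq3c_p/4$. Define $R,\cD,\ell$ as in \eqref{eq:defects} and \eqref{eq:linearpart}, and assume
\[
\norm{\partial^\alpha(X-\id,\nabla_y\pi,\eps\pi)}_{(2)}+\norm{\partial^\alpha\ell}_{(6/5)}\leq C_\alpha\Lambda^{|\alpha|+1},\qquad
\norm R_{(2)}+\norm\cD_{(6/5)}\leq A^2.
\]
If $A\leq c\Lambda^{-C}$, there is a motion $X^+$ with enthalpy $\pi$ such that
\[
\norm{\partial^\alpha(X^+-X)}_{(2)}+\norm{\partial^\alpha R^+}_{(2)}\leq C'_\alpha A\Lambda^{C(|\alpha|+1)}.
\]
The exponent $C$ is absolute. The constants $c$ and $C'_\alpha$ depend only on $p$ and the sequence $(C_\alpha)$.
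\end{lemma}
\begin{proof}
By the chain rule and \eqref{eq:linearpart}, $\norm{\partial^\alpha R}_{(2)}+\norm{\partial^\alpha\cD}_{(6/5)}\leq C'_\alpha\Lambda^{C(|\alpha|+1)}$. The Landau--Kolmogorov inequality between orders $0$ and $2|\alpha|$ improves this to $C'_\alpha A\Lambda^{C(|\alpha|+1)}$.

For each $t$, let $\Phi_\tau$, $0\leq\tau\leq1$, be the flow in $y$ of
\[
Y_\tau=-\frac{\nabla_y\Delta_y^{-1}\cD}{m_\tau},\qquad m_\tau=\sV(\eps^2\pi)+\tau\cD.
\]
Then $\partial_\tau m_\tau+\diver_y(m_\tau Y_\tau)=0$, so $(m_1\circ\Phi_1)\det\nabla_y\Phi_1=m_0$. Since $m_1=\det F$, the map $X^+=X\circ\Phi_1$ has Jacobian exactly $\sV(\eps^2\pi)$.

The operator $\nabla_y\Delta_y^{-1}$ maps $L^{6/5}\cap L^\infty$ to $L^2\cap L^\infty$. Hence $\norm{\partial^\alpha Y_\tau}_{(2)}\leq C'_\alpha A\Lambda^{C(|\alpha|+1)}$, and the smallness of $A$ gives $|\partial Y_\tau|\leq1$. Differentiating the flow equation and using Gronwall's inequality gives bounds of the same form for $\Phi_\tau-\id$. They pass to $X^+-X=\int_0^1(FY_\tau)\circ\Phi_\tau\,d\tau$, and then to $R^+-R$.
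\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:step}]
Let $\mathcal S$ be extension in time followed by a fixed smooth Fourier cutoff to frequencies at most $\lambda^2$ in $(t,y)$, with symbol equal to one near zero. It commutes with $\nabla_y$. If $\norm{\partial^\alpha\varphi}_{(r)}\lesssim\lambda^{|\alpha|}$ for all $\alpha$, then on $J$
\[
\norm{\partial^\alpha(\mathcal S\varphi-\varphi)}_{(r)}\lesssim\lambda^{-4N},\qquad
\norm{\partial^\alpha\mathcal S\varphi}_{(r)}\leq C_\alpha\lambda^{2|\alpha|}\norm\varphi_{(r)}\leq C_\alpha\lambda^{2|\alpha|+2}.
\]
The first estimate uses $2|\alpha|+4N$ derivatives of $\varphi$. In the second, $C_\alpha$ is absolute.

Apply $\mathcal S$ to $X^\sharp-\id$ and $\pi^\sharp$. The linear expression $\ell$ of the smoothed pair is $\mathcal S\ell^\sharp$. By \eqref{eq:sharpclose}--\eqref{eq:sharphigh}, this pair satisfies the hypotheses of Lemma~\ref{lem:moser} with $\Lambda=\lambda^2$, $A^2=\lambda^{-3N}$ and absolute constants $C_\alpha$. Let $X^+$ be the resulting motion.

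For large $Q$ and $N\geq3Q$, the lemma gives the residual bound in (a). It also gives the regularity bounds in (a) for $|\alpha|\geq1$. The constants in these bounds depend only on $\alpha$ and $p$; they are the lower bounds imposed on $(c_n)$. Moreover,
\[
\norm{\partial^\alpha(X^+-X^\sharp)}_{(2)}+\norm{\eps(\pi^+-\pi^\sharp)}_{(2)}\leq\lambda^{-N},\qquad|\alpha|\leq N/Q.
\]
This proves (c) and shows that \eqref{eq:sharpclose} holds for $X^+$.

Where $\vartheta\equiv1$, we have $F^\flat=F(I+g\,z_0\otimes k)$, and Lemma~\ref{lem:rankone} gives (b). On the remaining times $\omega\leq\lambda^{-4N}$. There $D^i(F^\flat-F)$ for $i\leq2$, $M_\lambda$ and $H_\lambda$ are all $\lesssim\mu^2\lambda^{-4N}$, so (b) holds again.

Finally, $\norm{D^i(F^\flat-I)}_{(2)}\leq P^C$ for $i\leq2$, with $C$ independent of $N$. This follows from (H1), (H2), the bound just given, and the formulas in the proof of Lemma~\ref{lem:rankone}. It gives the bounds of order zero in (a).
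\end{proof}

\section{The inductive construction}\label{sec:induction}

\subsection{The base flow}
Let $E_1,E_2,E_3$ be the standard basis. Fix a divergence-free field in $C_c^\infty(\R^3)$ whose gradient at the origin is $E_1\otimes E_2$. It generates an $H^\infty$ solution $u^E$ of the incompressible Euler equations on some interval $[-T^E,T^E]$ \cite{Kato72}. Let $X^E$ be its flow, with $X^E(0)=\id$. By the Calder\'on--Zygmund inequality, its pressure $p^E=(-\Delta)^{-1}\partial_i\partial_j(u^E_iu^E_j)$ has all derivatives in $L^{6/5}\cap L^\infty$.

The pair $(X^E,p^E\circ X^E)$ has $R=0$ and $\norm\cD_{(6/5)}\leq C\eps^2$. Apply Lemma~\ref{lem:moser} with a fixed $\Lambda$; the bound for $\ell$ follows from \eqref{eq:linearpart}. For small $\eps$ we obtain a motion $X_{-1}$ with
\begin{equation}\label{eq:base}
\norm{\partial^\alpha(X_{-1}-X^E)}_{(2)}+\norm{\partial^\alpha R_{-1}}_{(2)}\leq C_\alpha\eps.
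\end{equation}
Set $K=\cK(X^E)+2$. For $n\geq1$, choose $c_n$ large enough for Theorem~\ref{thm:step}, and larger than the constants in \eqref{eq:base} and the order-$n$ regularity bounds of $X_{-1}$. This fixes $c_K$, $Q$ and $Q_N$, independently of $\eps$.

\subsection{Parameters and induction hypotheses}
Let $N_0=400Q^2$, and let $L\geq\max(Q_{N_0},4Q)$ be a large constant. Define
\[
N_{j+1}=\begin{cases}N_j+1&\text{if }Q_{N_j+1}\leq2^{j+1}L,\\N_j&\text{otherwise.}\end{cases}
\]
Then $N_j\to\infty$, $N_j\leq N_0+j$ and $Q_{N_j}\leq2^jL$. For large $h_0$, put $P_0=h_0^2$, $\mu_0=P_0^4$, $\lambda_0=P_0^L$ and
\[
h_{j+1}=h_j^{100},\qquad P_{j+1}=P_j^{100Q},\qquad \mu_{j+1}=\lambda_j^{2Q},\qquad \lambda_{j+1}=\lambda_j^{N_j/2}.
\]
The ratio $\log\lambda_j/\log P_j$ at least doubles at each step. For large $L$ we therefore have
\begin{equation}\label{eq:parameters}
P_j\geq h_j^2,\qquad \mu_j\geq P_j^4,\qquad \lambda_j\geq\max(\mu_j^Q,P_j^{2^jL}),\qquad \frac{\log\mu_j}{\log h_j}\to\infty.
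\end{equation}
Also $N_{j+1}\log\lambda_{j+1}\leq2L(N_0+j+1)^{j+2}\log h_0$, whereas $h_j=h_0^{100^j}$. So for large $h_0$,
\begin{equation}\label{eq:gain}
h_{j+1}\exp\bigl(-h_j^{\delta/100}/6\bigr)\leq\lambda_{j+1}^{-4N_{j+1}}\qquad\text{for all }j\geq0.
\end{equation}
We fix $h_0$ large. We then fix $\eps_0$ so small that, for $\eps\leq\eps_0$, the motion $X_{-1}$ has residual at most $\lambda_0^{-2}$ at scale $\mu_0$, $\cK(X_{-1})\leq K-1$ and $|\det F_{-1}-1|\leq c_p/4$. None of the sequences above depends on $\eps$.

\begin{proposition}\label{prop:sequence}
For $0<\eps\leq\eps_0$ there are increasing times $t_j$, with $t_0=0$, such that $S_j=t_j+h_j^{-1/4}$ is nonincreasing, and motions $X_j$ on $J_j=[-2^{-j}h_0^{-1},S_j]$, with the following properties for $j\geq0$.
\begin{enumerate}[label=\textup{(I\arabic*)},leftmargin=*]
\item $X_j$ is obtained from $X_{j-1}$ by Theorem~\ref{thm:step} with parameters $(P_j,\mu_j,\lambda_j,N_j)$. For $j\geq1$ its starting time satisfies $t_{j-1}<s_j<t_j$. On $[s_j,S_j]\times\mathcal B$ the wave obeys
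\begin{equation}\label{eq:wavesize}
|\xi||v|\leq10h_j,\qquad 0\leq\xi\cdot M_{j-1}v\leq3|\xi||v|.
\end{equation}
\item At $y=0$, the triple $(M_{j-1},\xi,v)$ is a shear configuration of strength $h_j$ at $t_j$.
\item $\cK(X_j)\leq K$, $|\det F_j-1|\leq c_p/2$ and $|M_j|+|H_j|\leq100h_j$.
\end{enumerate}
\end{proposition}

\subsection{The inductive step}
\begin{proof}[Proof of Proposition~\ref{prop:sequence}]
\emph{The first wave.}
Take $s_0=\min J_0$ and $\omega\equiv h_0$. Choose $k$ and $v_0$ so that at $(t,y)=(0,0)$,
\[
v=h_0E_2,\qquad \xi=\cos\phi\,E_1+\sin\phi\,E_3,\qquad \tan\phi=h_0^{-\delta/50}.
\]
There the couplings are $a_0=\cos\phi+O(\eps)$ and $\beta_0=\sin\phi+O(\eps)$. The derivatives of $X_{-1}$ are bounded independently of $h_0$. So $M_{-1}$, $\xi$ and $v/h_0$ vary by $O(h_0^{-1/4})$ on $J_0\times\mathcal B$. For large $h_0$ this gives (H1)--(H3), \eqref{eq:wavesize} and (I2).

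\medskip\noindent\emph{The uniform bounds.}
Assume (I1) up to index $j$, and (I3) below it. We estimate the increments in \eqref{eq:K} using Theorem~\ref{thm:step}(b). The principal increments vanish outside $\mathcal B$, and $\tr M_\lambda=0$. By \eqref{eq:profile} and \eqref{eq:wavesize},
\begin{equation}\label{eq:increments}
|M_\lambda|+|H_\lambda|\leq70h_j,\qquad H_\lambda\leq60h_jP_j^{-1}I,\qquad
\norm{(M_\lambda,H_\lambda)}_{L^r}\leq Ch_j\mu_j^{-3/r}.
\end{equation}
The first bound gives $|M_j|+|H_j|\leq100h_j$.

Consider the product $|\dot X_j-\dot X_j(t,0)||M_j|$. Outside $\mathcal B$ it increases by at most $Ch_j\lambda_j^{-1/2}$. Inside $\mathcal B$, the bound $|\dot F_{j-1}|\leq P_j$ shows that it is at most $Ch_j(P_j/\mu_j+\lambda_j^{-1/2})$. With \eqref{eq:parameters}, we conclude that
\[
\cK(X_j)\leq\cK(X_{j-1})+Ch_j^{-1},\qquad |\det F_j-\det F_{j-1}|\leq\lambda_j^{-1/2}.
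\]
The sums of these increments over $j$ tend to zero as $h_0\to\infty$. This proves (I3).

\medskip\noindent\emph{The next wave.}
Assume (I1)--(I3) at index $j$. Apply Proposition~\ref{prop:amplify} to the configuration $(B,\bar\xi,\bar v)$ in (I2). Set $s_{j+1}=s$, $t_{j+1}=t_+$ and
\[
k=F_j(s,0)^T\xi_*,\qquad v_0=\kappa_0F_j(s,0)^{-1}v_*,
\]
where $\kappa_0\in[1/2,2]$ is chosen below. Then $k\cdot v_0=0$.

Since $\chi(0)=f'(0)=1$, Theorem~\ref{thm:step}(b) gives
\begin{equation}\label{eq:central}
|M_j(t,0)-B-\bar v\otimes\bar\xi|\leq\lambda_j^{-1/2},\qquad t_j\leq t\leq S_j.
\end{equation}
By Theorem~\ref{thm:step}(a), $M_j$ and $F_j^{\pm1}$ vary by at most $P_j^{CQ}\lambda_j^{-Q}$ over $|y|\leq1/\mu_{j+1}$ at each fixed time. For large $L$, all hypotheses of Proposition~\ref{prop:amplify} thus hold for $(M_j,\xi,v/\kappa_0)$ at every such label.

Part (a) of that proposition gives (H2) with $P=P_{j+1}$, and the required bounds for $k$ and $v_0$ follow from the regularity of $X_j$. The inequality \eqref{eq:gain} gives (H3). We have $\hat J_{j+1}\subset J_j$ and $\lambda_j^{-N_j}=\lambda_{j+1}^{-2}$, so Theorem~\ref{thm:step}(a) and (I3) give (H1). By \eqref{eq:parameters}, Theorem~\ref{thm:step} applies and defines $X_{j+1}$.

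Choose $\kappa_0$ so that $|\xi||v|=h_{j+1}$ at $(t_{j+1},0)$. Proposition~\ref{prop:amplify}(b) gives \eqref{eq:wavesize} and the required range for the new $\nu$. It also gives $a_{j+1}=a_j(1+O(h_j^{-\delta}))$. Since $a_0$ is close to one, every $a_j$ lies in $[1/2,2]$. Finally, \eqref{eq:identities} and (I3) give $|M_j|^2+|\dot M_j|\leq Ch_j^2\leq h_{j+1}^{1/20}$. This proves (I1) and (I2) at index $j+1$.
\end{proof}

\subsection{The limiting argument}
\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $T_\infty=\lim t_j$. Then $h_0^{-1/2}\leq t_1<T_\infty\leq S_0<1$.

\medskip\noindent\emph{Convergence.}
Fix $\alpha$. For all $j$ with $N_{j+1}\geq Q|\alpha|$, Theorem~\ref{thm:step}(c) gives
\[
\norm{\partial^\alpha(X_{j+1}-X_j)}_{(2)}\leq\lambda_j^{2Q|\alpha|-N_j/2}\qquad\text{on }[0,t_j].
\]
This is summable, because $N_j\to\infty$. Hence $X_j-\id$ converges in $C^\infty([0,T];H^\infty)$ for each $T<T_\infty$. The limit $X$ is a motion with zero residual. It defines a smooth solution $(\rho,u)$ of \eqref{eq:scaled} on $[0,T_\infty)$.

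\medskip\noindent\emph{Bounds.}
The estimate above and Theorem~\ref{thm:step}(a) bound $X-\id$, $\dot X$ and $\ddot X$ at $t=0$ in every $H^m$, uniformly in $\eps$. So $u(0)$ and $\nabla\pi(0)=-\ddot X(0)$ are uniformly bounded in every $H^m_x$. Summing Theorem~\ref{thm:step}(b) gives $\norm{\eps\pi}_{L^2}\leq C$. Since $1/\rho=\sV(\eps^2\pi)$, we get $\norm{\rho(0)-1}_{H^m}\leq C_m\eps$.

By (I3), $u$ and $\nabla\pi$ are bounded in $L^2\cap L^\infty$ on $[0,T_\infty)$, and $\diver u$ is bounded. Sobolev embedding then bounds $\pi$ in $L^\infty$. By \eqref{eq:parameters}, the $L^r$ bounds in \eqref{eq:increments} are summable for each $r<\infty$. Thus $\nabla u=M$ and $\nabla^2\pi=H$ are bounded in $L^r$ for $2\leq r<\infty$. All these bounds are uniform in $\eps$.

\medskip\noindent\emph{Blowup.}
For $i>j$, the principal increments of stage $i$ vanish at time $t_j$. By \eqref{eq:central} and Theorem~\ref{thm:step}(b),
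\[
|M(t_j,0)-\bar v\otimes\bar\xi|\leq h_j^{1/40}+1,
\]
where $\bar v\perp\bar\xi$ and $|\bar v||\bar\xi|=h_j$. Therefore $|\curl u(t_j,X(t_j,0))|\geq h_j/2\to\infty$.

Now return to the original variables, in which the solution is $(\rho(\eps t,x),\eps u(\eps t,x))$. By \eqref{eq:state}, it has all the properties in the theorem, with $T_*=T_\infty/\eps$, except that its datum is only known to lie in $H^\infty$.

\medskip\noindent\emph{Compact support.}
Let $\mathbf U$ be the deviation of this solution from $(1,0)$. Let $r\geq1+4T_*$. Take rescaled cutoffs $\chi_1,\chi_2$ such that $\chi_1=1$ on $|x|\leq4r$, $\chi_1=0$ on $|x|\geq5r$, $\chi_2=0$ on $|x|\leq r$, and $\chi_2=1$ on $|x|\geq2r$.

As $r\to\infty$, the datum $\chi_1\chi_2\mathbf U(0)$ tends to zero in $H^5$. By Lemma~\ref{lem:local}, for large $r$ it has a smooth solution $\mathbf U'$ on $[0,T_*]$ with $H^5$ norm at most $\eps^2$. The data of $\mathbf U$ and $\mathbf U'$ agree on $2r\leq|x|\leq4r$. So the two solutions agree near $|x|=3r$ for all $t<T_*$.

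Use $\mathbf U$ inside that sphere and $\mathbf U'$ outside. The result is the smooth solution with the compactly supported datum $\chi_1\mathbf U(0)$. It satisfies the same bounds, including \eqref{eq:mainbounds}. For large $r$, the points $X(t_j,0)$ lie inside the sphere. Its vorticity is therefore unbounded as $t\to T_*$, and $T_*$ is its maximal lifespan.
\end{proof}

\end{document}
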